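\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Hd}{\mathcal{H}^d}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Bh}{\widehat{B}}
\newcommand{\Bc}{\overline{B}}
\newcommand{\Ga}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\setm}{\setminus}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The sharp threshold for the dimension drop\\
of fractional and classical harmonic measure\\
on Ahlfors regular sets}
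\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract}
We determine when the harmonic measure for $(-\Delta)^s$, $0<s<1$, on an
Ahlfors $d$-regular set in $\R^n$, $n\ge2s$, must have dimension less than $d$.
This is so if $n-s\le d<n$, while for every $n-2s<d<n-s$ there is such a set whose
harmonic measure is comparable to its Hausdorff measure.
The proofs are carried out in the Caffarelli--Silvestre extension, and the
construction also covers $s=1$.
For the Laplacian in $\R^N$, this gives sets without dimension drop for all
$N-2<d<N-1$, and subsets of a hyperplane for all $N-2<d<N-\frac32$.
Both ranges are optimal among noninteger dimensions, and two questions of
Tolsa are thereby answered.
}

\section{Introduction}

Throughout the paper, $0<s\le1$ and $n\ge1$ are such that
\[
\beta:=n-2s\ge0,
\]
which only excludes $n=1$ with $s>\frac12$.
A compact set $E\subset\R^n$ of positive diameter is called
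(\emph{Ahlfors}) \emph{$d$-regular} if there is $C_0\ge1$ such that
\begin{equation} \label{eq-AD}
C_0^{-1}r^d\le \Hd(E\cap B(x,r))\le C_0r^d
\quad\text{for all } x\in E \text{ and } 0<r\le\diam E,
\end{equation}
where $\Hd$ is the $d$-dimensional Hausdorff measure.
No self-similarity of $E$ is assumed.

Up to a constant factor, the fundamental solution of $(-\Delta)^s$ is $\Ga(|x|)$, where
$\Ga(r)=r^{-\beta}/\beta$ if $\beta>0$ and $\Ga(r)=\log(1/r)$ if $\beta=0$.
The potential and the energy of a compactly supported measure $\nu$ are
\begin{equation} \label{eq-pot}
U^\nu(z)=\int\Ga(|z-y|)\,d\nu(y) \quad\text{and}\quad I(\nu)=\int U^\nu\,d\nu.
\end{equation}
Let $W(E)$ be the infimum of $I(\nu)$ over all probability measures on $E$.
For $d$-regular sets it is finite exactly when $d>\beta$.
When finite, it is attained by a unique measure $\om_E$, the Riesz equilibrium measure of $E$.
The function
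\[
V_E:=W(E)-U^{\om_E}
\]
solves $(-\Delta)^sV_E=0$ in $\R^n\setm E$ and serves as the Green function
with pole at infinity, and $\om_E$ is the corresponding \emph{$s$-harmonic measure}.

We are interested in whether $\om_E$ lives on a lower-dimensional part of $E$, i.e.\ whether
\[
\dim\om_E:=\inf\{\dim_H F: F\subset E \text{ is Borel and } \om_E(F)=1\}
\]
is less than $d$. This is known as the \emph{dimension drop}.
The following theorem shows that the dividing dimension is $n-s$.
Its two parts are proved in Sections~\ref{sect-ex} and~\ref{sect-drop}.

\begin{thm} \label{thm-main}
Let $n-2s<d<n$.
\begin{enumerate}
\item[\rm(a)] If $0<s\le1$ and $d<n-s$, then there are a $d$-regular set
$E\subset\R^n$ and $C\ge1$ such that
\begin{equation} \label{eq-comparable}
C^{-1}\Hd(A)\le\om_E(A)\le C\Hd(A) \quad\text{for all Borel sets } A\subset E.
\end{equation}
\item[\rm(b)] If $0<s<1$ and $d\ge n-s$, then every $d$-regular set $E\subset\R^n$ satisfies
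\[
\dim\om_E\le d-\eps,
\]
where $\eps>0$ depends only on $n$, $s$, $d$ and $C_0$.
\end{enumerate}
\end{thm}

For the sets in (a), the Green function decays at one and the same rate at all
points of $E$, namely
\[
V_E(x)\simeq\dist(x,E)^{d-n+2s} \quad\text{near } E,
\]
see Proposition~\ref{prop-Green}.
Part (b) does not extend to $d=n$, nor to $s=1$ and $d=n-1$, as is shown by balls
and spheres, respectively.

For the classical harmonic measure in $\R^N$, the dimension drop has a long history.
The dimension of harmonic measure is at most $1$ in the plane, by
Jones--Wolff~\cite{JW}. In general it is bounded away from $N$, by Bourgain~\cite{Bou},
but it can exceed $N-1$, by Wolff~\cite{Wolff}.
Starting with Carleson~\cite{Car}, the drop was established for many Cantor type sets
and repellers, see e.g.\ Batakis~\cite{Bat}, Volberg~\cite{Vol} and Zdunik~\cite{Zdu}.
This led to the question, going back to Volberg, whether it occurs on every
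Ahlfors regular set of noninteger dimension.

Azzam~\cite{Azz} showed that it does when $d>N-1$.
Tolsa~\cite{Tol} proved it for $N-\frac32\le d<N-1$, provided that $E$ lies in
a hyperplane or in a $C^1$ hypersurface.
In the opposite direction, David--Jeznach--Julia~\cite{DJJ} constructed Ahlfors regular
Cantor sets of small dimension in the plane, on which the harmonic and Hausdorff
measures are comparable. Their sets can be placed on a line when $d<0.249$.
Two problems were then posed in the introduction to~\cite{Tol}.
The first is to locate the threshold for subsets of a line, known to lie
between $0.249$ and~$\frac12$.
The second is to decide whether the drop occurs for all planar $d$-regular sets
once $d<1$ is sufficiently close to~$1$.
The cases $s=\frac12$ and $s=1$ of Theorem~\ref{thm-main}\,(a) settle both problems,
in every dimension.

\begin{thm} \label{thm-harm}
Let $N\ge2$ and $N-2<d<N-1$. Then there is a $d$-regular set $E\subset\R^N$ such that
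$\R^N\setm E$ is connected and its harmonic measure, with any fixed pole, is comparable
to $\Hd|_E$.
If $d<N-\frac32$, then $E$ can be chosen within a hyperplane.
\end{thm}

Thus the threshold on a line is exactly $\frac12$, the second question has a negative
answer, and the ranges in the above theorems of Azzam and Tolsa cannot be enlarged.
For $s=\frac12$, Theorem~\ref{thm-main}\,(b) is Tolsa's theorem for hyperplanes.
We are not aware of earlier results of this kind for other $s<1$.

Our starting point is the approach to nonlocal boundary behaviour in Bj\"orn~\cite{Bj}.
There, the extension of Caffarelli--Silvestre~\cite{CS} is used to replace the fractional
Dirichlet problem in $\R^n\setm E$, for an arbitrarily rough $E$, by the Dirichlet problem for
\begin{equation} \label{eq-ext}
\Div(|t|^{1-2s}\nabla U(x,t))=0 \quad\text{in } \R^{n+1}\setm(E\times\{0\}).
\end{equation}
The local theory of degenerate equations then yields a Wiener criterion and decay estimates.
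(For a recent use of \eqref{eq-ext} for Riesz capacities, see Clark--Laugesen~\cite{CL}.)
We use this correspondence in both directions.
The local theory provides the pointwise bounds for $V_E$, on which both parts of
Theorem~\ref{thm-main} rest. Conversely, for $s=\frac12$, it turns the classical
harmonic measure on flat sets into a problem in $\R^n$, where equilibrium measures and
Poisson kernels of balls are explicit.

As in~\cite{DJJ}, the sets in Theorem~\ref{thm-main}\,(a) are built one generation at a time,
adapted to the potential of the preceding generation.
However, we prescribe neither the number nor the positions of the pieces.
Instead, each generation almost minimizes the energy plus a fixed cost per ball.
This can be seen as a discrete version of the free boundary problem of Alt--Caffarelli~\cite{AC}.
For (b), we touch $E$ by a ball from outside, as was done in~\cite{Azz} and~\cite{Tol},
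and use the nonlocal Poisson kernel to gain a logarithm at the endpoint $d=n-s$.
The final passage from oscillating densities to a dimension bound is due to
Bourgain~\cite{Bou} and Batakis~\cite{Bat}.

\section{Potentials and the extended equation}
\label{sect-pot}

This section collects the estimates for potentials that will be needed later.
We write $a\lesssim b$ if $a\le Cb$, and $a\simeq b$ if $a\lesssim b\lesssim a$.
Unless stated otherwise, such constants, as well as $c,C>0$, depend only on $n$ and~$s$.

The following facts are classical, see Landkof~\cite[Chapters~I, II and~V]{Lan}.
For $n=1$ and $s=\frac12$, they are statements about logarithmic potentials in the plane.
\begin{enumerate}
\item[(P1)] If $\eta$ is a compactly supported signed measure with $\eta(\R^n)=0$
and $I(|\eta|)<\infty$, then $I(\eta)\ge0$.
\item[(P2)] If $W(E)<\infty$, then $V_E\ge0$ in $\R^n$, and $V_E=0$ almost everywhere
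on $E$ with respect to each positive measure of finite energy.
\item[(P3)] If $K$ is a finite union of closed balls, then $V_K=0$ everywhere on $K$.
\item[(P4)] The equilibrium measure of the closed unit ball is $c(1-|x|^2)^{-s}\,dx$ if $s<1$,
and the normalized surface measure on the unit sphere if $s=1$.
\end{enumerate}

For $s<1$, let $X=\R^{n+1}$, with points $z=(x,t)$ and the measure
$d\mu=|t|^{1-2s}\,dx\,dt$. We regard $\R^n$ as the hyperplane $\{t=0\}$ in $X$.
For $s=1$, let $X=\R^n$, let $\mu$ be the Lebesgue measure and read \eqref{eq-ext}
as the Laplace equation.
Open balls in $\R^n$ and $X$ are denoted by $B(x,r)$ and $\Bh(z,r)$, respectively.
In both cases, $\mu$ is invariant under translations by vectors in $\R^n$, and
$\mu(\Bh(x,r))=cr^{\beta+2}$ for $x\in\R^n$.
From now on, solutions and subsolutions refer to the equation in~\eqref{eq-ext}.

Since $|t|^{1-2s}$ is an $A_2$ weight, the results in Fabes--Kenig--Serapioni~\cite{FKS} and
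Heinonen--Kilpel\"ainen--Martio~\cite[Chapters~3, 6 and~7]{HKM} are available.
We shall use the comparison principle, the scale invariant Harnack inequality for
nonnegative solutions, and the estimate
\begin{equation} \label{eq-sup}
\sup_{\Bh(z,r)}v\le\frac{C}{\mu(\Bh(z,2r))}\int_{\Bh(z,2r)}v\,d\mu
\end{equation}
for continuous nonnegative subsolutions $v$ in $X$.

For $y\in\R^n$, the function $z\mapsto\Ga(|z-y|)$ is a multiple of the fundamental solution
with pole at $y$, see~\cite{CS}.
If $\nu$ is a finite positive measure with compact support in $\R^n$, then \eqref{eq-pot} therefore
defines $U^\nu$ in all of $X$, and $U^\nu$ is a solution in $X\setm\supp\nu$.
Replacing $\Ga$ by $\min\{\Ga,j\}$ exhibits $b-U^\nu$, $b\in\R$, as a decreasing limit
of continuous subsolutions in~$X$. Hence \eqref{eq-sup} holds for $v=b-U^\nu$ whenever $v\ge0$.

In particular, this applies to $V_E$, which is nonnegative in $X$ because of (P2) and the inequality
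$U^\nu(x,t)\le U^\nu(x,0)$.
If $K$ is as in (P3), then $V_K$ is upper semicontinuous, nonnegative and zero on $K$,
and is thus continuous in~$X$.

For $x\in\R^n$, let $\M v(x,r)$ be the average of $v$ over the sphere $\partial\Bh(x,r)$,
with respect to the surface measure multiplied by the density of $\mu$.

\begin{lem} \label{lem-mean}
Let $v=b-U^\nu\ge0$ in $X$, with $\nu$ as above. Then for all $x\in\R^n$ and $r>0$,
\begin{equation} \label{eq-mean}
\M v(x,r)=b-\int\Ga(\max\{|x-y|,r\})\,d\nu(y)
=v(x)+\int_0^r\nu(B(x,u))\,\frac{du}{u^{\beta+1}}.
\end{equation}
Moreover,
\begin{equation} \label{eq-sup-mean}
\sup_{\Bh(x,r)}v\lesssim\M v(x,2r) \quad\text{and}\quad
\nu(\Bc(x,r))\lesssim r^\beta\M v(x,2r).
\end{equation}
\end{lem}

\begin{proof}
Fix $y\ne x$ and let $f(r)$ be the average of $\Ga(|\cdot-y|)$ over $\partial\Bh(x,r)$.
Then $f$ is continuous and $f(0+)=\Ga(|x-y|)$.
For $r\ne|x-y|$, the quantity $r^{\beta+1}f'(r)$ is a fixed multiple of the weighted flux of
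$\Ga(|\cdot-y|)$ through this sphere.
By the divergence theorem, it vanishes for $r<|x-y|$.
For $r>|x-y|$, it has the same value as for spheres centred at $y$, namely $r^{\beta+1}\Ga'(r)=-1$.
Hence $f(r)=\Ga(\max\{|x-y|,r\})$, which is trivially true also for $y=x$.
Integration with respect to $\nu$ and Fubini's theorem give~\eqref{eq-mean}.

In particular, $\M v(x,r)$ is nondecreasing in $r$, so the first estimate
in~\eqref{eq-sup-mean} follows from~\eqref{eq-sup}.
For the second one, use \eqref{eq-mean} with radius $2r$ and keep only the integral over $(r,2r)$.
\end{proof}

In the remaining lemmas of this section, $K\subset\R^n$ is a finite union of closed balls.

\begin{lem} \label{lem-comp}
Let $v=b-U^\nu$ be continuous in $X$, where $\nu$ is a compactly supported probability
measure on $\R^n$. Then
\[
v\le V_K+\max_Kv \quad\text{in } X.
\]
\end{lem}

\begin{proof}
The function $v-V_K$ is continuous, equals $v$ on $K$ and is a subsolution in $X\setm K$.
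Since $\nu$ and $\om_K$ have the same mass, it tends to $b-W(K)$ at infinity.
As $U^{\om_K}\le W(K)$, we have
\[
b-W(K)\le b-\int U^{\om_K}\,d\nu=\int v\,d\om_K\le\max_Kv,
\]
and the comparison principle applies.
\end{proof}

The next lemma is the source of the exponent $s$ in Theorem~\ref{thm-main}\,(a).

\begin{lem} \label{lem-barrier}
If $x\in\Bc(y,r)\subset K$ and $0<\tau\le r$, then
\[
\sup_{\Bh(x,\tau)}V_K\lesssim\Bigl(\frac{\tau}{r}\Bigr)^s\sup_{\Bh(y,2r)}V_K.
\]
\end{lem}

\begin{proof}
Dilating $K$ only multiplies the dilated Green function by a constant, so we can assume
that $Q:=\Bc(y,r)$ is the closed unit ball.
By (P4), $\om_Q(B(x,u))\lesssim u^{n-s}$.
Since $n-s-\beta=s$ and $V_Q(x)=0$, Lemma~\ref{lem-mean} shows that
$V_Q\lesssim\tau^s$ in $\Bh(x,\tau)$.

On the other hand, $V_Q$ is a nonconstant nonnegative solution in the connected set $X\setm Q$,
and so $V_Q\ge c$ on $\partial\Bh(0,2)$, by the Harnack inequality.
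As $V_K$ is a subsolution vanishing on $Q$, the comparison principle in $\Bh(0,2)\setm Q$ yields
$V_K\le c^{-1}V_Q\sup_{\Bh(0,2)}V_K$ in $\Bh(0,2)$.
\end{proof}

\begin{lem} \label{lem-energy}
If $\eta$ is as in {\rm(P1)}, then
\begin{equation} \label{eq-energy}
I(\om_K+\eta)=W(K)-2\int V_K\,d\eta+I(\eta).
\end{equation}
In particular, every signed measure $\nu$ on $K$ with $\nu(K)=1$ and $I(|\nu|)<\infty$
satisfies $I(\nu)\ge W(K)$.
\end{lem}

\begin{proof}
Expand the energy and note that $\int U^{\om_K}\,d\eta=-\int V_K\,d\eta$, because $\eta(\R^n)=0$.
For the last statement, take $\eta=\nu-\om_K$ and use (P1) and (P3).
\end{proof}

\section{Sets without dimension drop}
\label{sect-ex}

In this section, $\beta<d<n-s$, so that
\[
\ka:=d-\beta \quad\text{satisfies}\quad 0<\ka<s.
\]
The ratio between consecutive generations will be a number $0<\la<\frac1{20}$, and we put
$L=\log(1/\la)$.
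A statement holds \emph{for small $\la$} if it holds for all $\la$ below a positive bound depending
only on $n$, $s$ and $d$. It is essential that the constants $c$ and $C$ do not depend on $\la$.
For a nonempty finite set $Y\subset\R^n$, let
\[
K(Y,r)=\bigcup_{y\in Y}\Bc(y,r).
\]
The balls are allowed to overlap.

\begin{deff} \label{def-bal}
The set $Y$ is \emph{$r$-balanced} if $K=K(Y,r)$ satisfies
\[
\sup_{\Bh(y,5r)}V_K\le L^3r^\ka \quad\text{and}\quad
\om_K(\Bc(y,r))\ge L^{-3}r^d \quad\text{for all } y\in Y.
\]
\end{deff}

Let $Y$ be $r$-balanced and $x\in\R^n$. If $\dist(x,K)\le\frac12r$, then $B(x,u)$ contains one of the balls
$\Bc(y,r)$, $y\in Y$, for all $u>\frac52r$. Thus \eqref{eq-mean} gives
\begin{equation} \label{eq-lower}
\M V_K(x,3r)-V_K(x)\ge cL^{-3}r^\ka \quad\text{if } \dist(x,K)\le\tfrac12r.
\end{equation}

The following proposition leads from one generation to the next without any loss
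in the constants.

\begin{prop} \label{prop-step}
For small $\la$, the following is true.
Let $Y_0$ be $r$-balanced, $K=K(Y_0,r)$ and $\rho=\la r$.
Then there is a $\rho$-balanced set $Y\subset K$ such that $K'=K(Y,\rho)$ satisfies
\begin{equation} \label{eq-close}
\sup_X|V_{K'}-V_K|\le CL\rho^\ka.
\end{equation}
\end{prop}

\begin{proof}
Call a finite set $Y\subset K$ \emph{admissible} if $\dist(x,Y)\le4r$ for all $x\in K$, and let
\[
J(Y)=W(K(Y,\rho))+\rho^{d+\ka}\,\#Y.
\]
The set $Y_0$ is admissible, and $J$ is bounded from below because all the sets $K(Y,\rho)$
lie in one ball. We can therefore fix an admissible $Y$ such that
\begin{equation} \label{eq-min}
J(Y)\le J(Z)+\tfrac12\rho^{d+\ka} \quad\text{for all admissible } Z.
\end{equation}
Write $K'=K(Y,\rho)$, $V=V_K$, $V'=V_{K'}$ and $\om'=\om_{K'}$.

To estimate energies, we use the truncated potentials
\[
T\nu(x)=\int_0^{6r}\nu(B(x,u))\,\frac{du}{u^{\beta+1}}
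=\int\max\{\Ga(|x-y|)-\Ga(6r),0\}\,d\nu(y), \quad x\in\R^n.
\]
Adding a constant to $\Ga$ does not change the energy of a measure with zero total mass.
Hence, if $\nu$ and $\nu'$ are positive measures of finite energy and equal mass, both carried by
a set of diameter at most $6r$, then
\begin{equation} \label{eq-T}
I(\nu-\nu')\le\int T\nu\,d\nu+\int T\nu'\,d\nu'.
\end{equation}
Let $\nu_y$ be the normalized Lebesgue measure on $B(y,\rho)$. Since
\begin{equation} \label{eq-log}
\int_\rho^{6r}\frac{du}{u^{\beta+1}}\le\rho^{-\beta}\log\frac{6}{\la}\lesssim L\rho^{-\beta}
\end{equation}
and $\nu_y(B(x,u))\le\min\{1,(u/\rho)^n\}$, we have
\begin{equation} \label{eq-Tnu}
T\nu_y\lesssim L\rho^{-\beta} \quad\text{in } \R^n.
\end{equation}

\emph{Step\/ {\rm1}. Adding a ball.}
Consider the horizontal average
\[
\overline V(z)=\int V'(z+\xi)\,d\nu_0(\xi)=W(K')-U^{\om'*\nu_0}(z), \quad z\in X,
\]
which is a continuous function.
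Given $x\in K$, find $y\in Y$ with $|x-y|\le4r$.
The set $Z=Y\cup\{x\}$ is admissible, and the signed measure $\om'+\rho^d(\nu_x-\nu_y)$ is carried by
$K(Z,\rho)$ and has mass one.
As $V'=0$ on $B(y,\rho)$, we get from \eqref{eq-min} and Lemma~\ref{lem-energy} that
\[
W(K')-\tfrac32\rho^{d+\ka}\le W(K(Z,\rho))
\le W(K')-2\rho^d\,\overline V(x)+\rho^{2d}I(\nu_x-\nu_y).
\]
By \eqref{eq-T} and \eqref{eq-Tnu}, the last term is at most $CL\rho^{2d-\beta}=CL\rho^{d+\ka}$.
Thus $\overline V\le CL\rho^\ka$ on $K$, and Lemma~\ref{lem-comp} implies that
\begin{equation} \label{eq-Vbar}
\overline V\le V+CL\rho^\ka \quad\text{in } X.
\end{equation}

\emph{Step\/ {\rm2}. The upper bounds.}
Let $x\in K$. Since $Y_0$ is $r$-balanced and $\ka<s$, Lemma~\ref{lem-barrier} shows that for small $\la$,
\begin{equation} \label{eq-V-small}
\sup_{\Bh(x,11\rho)}V\le C\la^sL^3r^\ka=CL^3\la^{s-\ka}\rho^\ka\le\rho^\ka.
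\end{equation}
(This is the only place where $d<n-s$ is used.)
Because $V'\ge0$ and $\mu$ is invariant under horizontal translations,
\[
\int_{\Bh(x,10\rho)}V'\,d\mu\le\int_{\Bh(x,11\rho)}\overline V\,d\mu.
\]
Combining this with \eqref{eq-sup}, \eqref{eq-Vbar} and \eqref{eq-V-small}, we obtain
\begin{equation} \label{eq-upper}
\sup_{\Bh(x,5\rho)}V'\le CL\rho^\ka \quad\text{for all } x\in K.
\end{equation}
For small $\la$, this gives the first condition in Definition~\ref{def-bal} for $Y$ and $\rho$.
Moreover, $\max_KV'\le CL\rho^\ka$ by \eqref{eq-upper}, and $\max_{K'}V\le\rho^\ka$ by \eqref{eq-V-small}.
Two applications of Lemma~\ref{lem-comp} now prove~\eqref{eq-close}.

\emph{Step\/ {\rm3}. No ball is needed for admissibility.}
For $y\in Y$, let $\sigma_y$ be the restriction of $\om'$ to $\Bc(y,\rho)$ and let $q_y$ be its mass.
By \eqref{eq-sup-mean} and \eqref{eq-upper},
\begin{equation} \label{eq-q}
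q_y\lesssim L\rho^d.
\end{equation}
We claim that
\begin{equation} \label{eq-Tsigma}
T\sigma_y\lesssim L^2\rho^\ka \quad\text{in } \R^n.
\end{equation}
Indeed, the part of $T\sigma_y(x)$ with $u<\rho$ vanishes if $|x-y|\ge2\rho$.
If $|x-y|<2\rho$, it is at most $\M V'(x,\rho)\lesssim L\rho^\ka$, by \eqref{eq-mean} and \eqref{eq-upper}.
The part with $u>\rho$ is estimated by \eqref{eq-log} and~\eqref{eq-q}.

Now let $x\in K$ and let $k$ be the number of points $y\in Y$ with $|x-y|\le4r$.
The corresponding balls $\Bc(y,\rho)$ cover $K'\cap B(x,3r)$. Hence \eqref{eq-Tsigma}, \eqref{eq-mean},
\eqref{eq-close} and \eqref{eq-lower} yield
\begin{align*}
CkL^2\rho^\ka&\ge\int_0^{3r}\om'(B(x,u))\,\frac{du}{u^{\beta+1}}=\M V'(x,3r)-V'(x)\\
&\ge cL^{-3}r^\ka-2CL\rho^\ka=(cL^{-3}\la^{-\ka}-2CL)\rho^\ka.
\end{align*}
As $\ka>0$, it follows that $k\ge2$ for small $\la$.
Consequently, $Y\setm\{y\}$ is admissible for every $y\in Y$.

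\emph{Step\/ {\rm4}. Removing a ball.}
Let $y\in Y$ and $Z=Y\setm\{y\}$. By Step~3, there is $y'\in Z$ with $|y-y'|\le4r$.
The probability measure $\om'-\sigma_y+q_y\nu_{y'}$ is carried by $K(Z,\rho)\subset K'$,
and $V'=0$ on $K'$. Thus \eqref{eq-min} and \eqref{eq-energy} imply that
\[
W(K')+\tfrac12\rho^{d+\ka}\le W(K(Z,\rho))\le W(K')+I(\sigma_y-q_y\nu_{y'}).
\]
Using \eqref{eq-T}, \eqref{eq-Tsigma}, \eqref{eq-Tnu} and \eqref{eq-q}, we conclude that
\[
\rho^{d+\ka}\lesssim q_yL^2\rho^\ka+q_y^2L\rho^{-\beta}\lesssim q_yL^2\rho^\ka.
\]
So $q_y\ge cL^{-2}\rho^d\ge L^{-3}\rho^d$ for small $\la$, which is the second condition
in Definition~\ref{def-bal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}\,{\rm(a)}]
For small $\la$, the set $Y_0=\{0\}$ is $1$-balanced.
Let $r_k=\la^k$. Proposition~\ref{prop-step} provides $r_k$-balanced sets $Y_k$ with
$Y_{k+1}\subset K_k:=K(Y_k,r_k)$, such that the functions $V_k:=V_{K_k}$ satisfy
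$|V_{k+1}-V_k|\le CLr_{k+1}^\ka$ in $X$.
Hence $V_k$ converge uniformly to a continuous function $V$ and, for small $\la$,
\begin{equation} \label{eq-limit}
\sup_X|V-V_k|\le2CL\la^\ka r_k^\ka.
\end{equation}
Since $V_{k+1}-V_k$ tends to $W(K_{k+1})-W(K_k)$ at infinity, also $W(K_k)$ converge, to $W$ say.

For $j\ge k$, every point of $K_j$ is within distance $\sum_{i>k}r_i\le\frac12r_k$ from $K_k$.
A subsequence of $\om_{K_j}$ therefore converges weakly to a probability measure $\om$
with compact support $E$, and
\begin{equation} \label{eq-near}
\dist(x,K_k)\le\tfrac12r_k \quad\text{for all } x\in E \text{ and } k\ge0.
\end{equation}
Passing to the limit in the first equality in \eqref{eq-mean} gives
\[
\M V(x,r)=W-\int\Ga(\max\{|x-y|,r\})\,d\om(y), \quad x\in\R^n,\ r>0.
\]
Letting $r\to0$ shows that $V=W-U^\om$ in $\R^n$, and that \eqref{eq-mean} holds for $V$ and $\om$.

Let $x\in E$. By \eqref{eq-near}, the sphere $\partial\Bh(x,3r_k)$ lies in $\Bh(y,5r_k)$ for some $y\in Y_k$.
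Together with \eqref{eq-lower}, this shows that
\[
cL^{-3}r_k^\ka\le\M V_k(x,3r_k)\le L^3r_k^\ka.
\]
We now fix $\la$ so small that, in addition to the earlier requirements, the right-hand side
of \eqref{eq-limit} is at most $\frac12cL^{-3}r_k^\ka$.
In the rest of the proof, the comparison constants may depend on $d$ and $\la$.
Then $\M V(x,3r_k)\simeq r_k^\ka$ for all $k$. It follows that $V(x)=0$ and, by monotonicity,
\begin{equation} \label{eq-power}
\M V(x,r)=\int_0^r\om(B(x,u))\,\frac{du}{u^{\beta+1}}\simeq r^\ka
\quad\text{for } x\in E \text{ and } 0<r\le3.
\end{equation}

Let $0<r\le1$. The integral over $(r,2r)$ shows that $\om(B(x,r))\lesssim r^d$.
By \eqref{eq-power}, there is $0<\delta<1$, independent of $x$ and $r$, such that
$\M V(x,\delta r)\le\frac12\M V(x,r)$. Hence
\[
r^\ka\lesssim\int_{\delta r}^r\om(B(x,u))\,\frac{du}{u^{\beta+1}}\lesssim r^{-\beta}\om(B(x,r)).
\]
We have thus shown that $\om(B(x,r))\simeq r^d$ for all $x\in E=\supp\om$ and $0<r\le1$.
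By the density theorem in Mattila~\cite[Theorem~6.9]{Mat}, $\om$ is comparable to $\Hd|_E$,
and so $E$ is $d$-regular.

Finally, $U^\om=W$ on $E$. Therefore every probability measure $\nu$ on $E$ with finite
energy satisfies $I(\nu)=I(\om)+I(\nu-\om)\ge I(\om)$, by (P1). This means that $\om=\om_E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-harm}]
Apply Theorem~\ref{thm-main}\,(a) with $n=N$ and $s=1$.
If $d<N-\frac32$, apply it instead with $n=N-1$ and $s=\frac12$, which gives a subset of a hyperplane.
In both cases, $X=\R^N$, $\beta=N-2$ and $\Ga$ is the Newtonian (or logarithmic) kernel in $\R^N$.
So $\om_E$ is the classical equilibrium measure of $E$ in $\R^N$.
The complement of $E$ is connected, since $d<N-1$.

The equilibrium measure is a constant multiple of the balayage onto $E$ of the surface measure
on a large sphere surrounding $E$, i.e.\ of the average of the harmonic measures with poles on this sphere.
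By the Harnack inequality, it is comparable to the harmonic measure with any fixed pole,
and \eqref{eq-comparable} finishes the proof.
\end{proof}

The construction also determines the boundary decay of the Green function.

\begin{prop} \label{prop-Green}
Let $E$ be the set constructed above. Then
\[
V_E(z)\simeq\dist(z,E)^{d-n+2s} \quad\text{for all } z\in X \text{ with } \dist(z,E)\le\tfrac12,
\]
with comparison constants depending only on $n$, $s$ and $d$.
\end{prop}

\begin{proof}
We know that $V_E=0$ on $E$. Let $r=\dist(z,E)=|z-x|>0$, where $x\in E$.
The upper bound follows from \eqref{eq-sup-mean} and~\eqref{eq-power}.
By \eqref{eq-power}, there is also $z'\in\partial\Bh(x,r)$ with $V_E(z')\gtrsim r^\ka$,
and the upper bound forces $\dist(z',E)\gtrsim r$.

If $z'\ne z$, we connect these points as in David--Feneuil--Mayboroda~\cite[Chapter~2]{DFM}.
The set $E\cap\Bh(x,3r)$ can be covered by $\lesssim\delta^{-d}$ balls of radius $\delta r$.
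Project the doubles of these balls onto the hyperplane orthogonal to $z-z'$.
The projections have total measure $\lesssim\delta^{N-1-d}r^{N-1}$, where $N=\dim X>d+1$.
So for a sufficiently small fixed $\delta>0$, some translate of the segment $[z,z']$, by a vector
of length at most $\frac12\dist(z',E)$, stays at distance at least $\delta r$ from $E$.
The Harnack inequality along this segment gives $V_E(z)\simeq V_E(z')$.
\end{proof}

\section{The dimension drop}
\label{sect-drop}

We now assume that $0<s<1$ and that $E\subset\R^n$ is $d$-regular with $\beta<d<n$.
As before, $\ka=d-\beta$. Constants may from now on depend also on $d$ and on $C_0$ in~\eqref{eq-AD}.
After a dilation, $\diam E=1$. Write
\[
\om=\om_E, \quad V=V_E, \quad \sigma=\Hd|_E \quad\text{and}\quad
\Theta(x,r)=\frac{\om(B(x,r))}{r^d}.
\]
Note that $\sigma(B(y,u))\lesssim u^d$ for all $y\in\R^n$ and $u>0$.
In particular, $\sigma$ has finite energy, and so $V=0$ $\sigma$-almost everywhere, by (P2).

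Since $d<n$, the set $E$ is porous: there is $\eps_0>0$ such that
\begin{equation} \label{eq-porous}
\begin{gathered}
\text{every ball of radius $r\le1$ in $\R^n$ contains}\\
\text{a ball of radius $2\eps_0r$ which does not meet $E$.}
\end{gathered}
\end{equation}
Indeed, if a ball of radius $r$ contains no such ball, then it contains $\gtrsim\eps_0^{-n}$
disjoint balls of radius $\eps_0r$ centred in $E$. By \eqref{eq-AD}, $\eps_0^{d-n}\lesssim1$,
which is impossible for small $\eps_0$.

The extended equation makes it possible to compare $V$ with the densities $\Theta$.

\begin{lem} \label{lem-dens}
Let $x\in E$ and $0<r\le1$. Then
\begin{equation} \label{eq-dens-up}
\sup_{\Bh(x,r)}V\lesssim r^\ka\Theta(x,5r).
\end{equation}
Moreover, if $y\in B(x,r)$ and $\dist(y,E)\ge\frac14\eps_0r$, then
\begin{equation} \label{eq-dens-low}
V(y)\gtrsim r^\ka\Theta(x,r).
\end{equation}
\end{lem}

\begin{proof}
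For $\sigma$-almost all $w\in B(x,r)$, we have $V(w)=0$ and hence, by Lemma~\ref{lem-mean},
\[
\sup_{\Bh(x,r)}V\le\sup_{\Bh(w,2r)}V\lesssim\int_0^{4r}\om(B(w,u))\,\frac{du}{u^{\beta+1}}.
\]
For $u\le4r$, Fubini's theorem gives
\[
\int_{B(x,r)}\om(B(w,u))\,d\sigma(w)\le\int_{B(x,5r)}\sigma(B(y,u))\,d\om(y)
\lesssim u^d\om(B(x,5r)).
\]
Averaging over $w$, and using $\sigma(B(x,r))\gtrsim r^d$ and $d>\beta$, proves~\eqref{eq-dens-up}.

Next, consider the point $z=(x,r)\in X$. Since $V(x)\ge0$ and $\Ga$ is decreasing,
\[
V(z)\ge V(z)-V(x)=\int\Bigl(\Ga(|x-w|)-\Ga\bigl(\sqrt{|x-w|^2+r^2}\,\bigr)\Bigr)\,d\om(w)
\gtrsim r^{-\beta}\om(B(x,r)).
\]
The polygonal path from $z$ via $(y,r)$ to $(y,0)$ has length at most $2r$ and stays at
distance $\gtrsim r$ from $E$.
The Harnack inequality for \eqref{eq-ext} along this path yields~\eqref{eq-dens-low}.
\end{proof}

We next return to $\R^n$. The Poisson kernel of M.~Riesz for the ball $D=B(y_0,R_0)$ is
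\[
P_D(p,y)=c\biggl(\frac{R_0^2-|p-y_0|^2}{|y-y_0|^2-R_0^2}\biggr)^{s}\frac{1}{|p-y|^n},
\quad p\in D,\ y\notin\overline D.
\]
It has integral one with respect to $y$, and
\[
\int_{\R^n\setm\overline D}P_D(p,y)\Ga(|y-w|)\,dy=\Ga(|p-w|) \quad\text{for } w\notin\overline D,
\]
see Landkof~\cite[Chapter~I]{Lan} or Bucur~\cite{Buc}, where also $n=2s$ is covered.
So $V$ is reproduced by $P_D$ when $\overline D\cap E=\emptyset$.
As $V\ge0$, exhausting $D$ by smaller concentric balls and using Fatou's lemma shows that
\begin{equation} \label{eq-Poisson}
V(p)\ge\int_{\R^n\setm\overline D}P_D(p,y)V(y)\,dy
\quad\text{whenever } p\in D \text{ and } D\cap E=\emptyset.
\end{equation}

\begin{prop} \label{prop-touch}
Let $x\in E$ and $0<R\le1$. Then there are $x_0\in E\cap B(x,\frac12R)$ and
$\frac12\eps_0R\le R_0\le\frac14R$ such that for all $0<\tau\le R_0$,
\begin{equation} \label{eq-touch}
\Theta(x_0,10\tau)\gtrsim\sum_{j\ge1,\ 4^j\tau\le R_0}4^{j(\ka-s)}\Theta(x_0,4^j\tau).
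\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq-porous}, there is $y_0\in B(x,\frac14R)$ with $R_0:=\dist(y_0,E)\ge\frac12\eps_0R$.
Clearly, $R_0<\frac14R$. Let $x_0\in E$ be a point closest to $y_0$, and put
\[
D=B(y_0,R_0), \quad e=\frac{x_0-y_0}{R_0} \quad\text{and}\quad p=x_0-\tau e\in D.
\]
Then $|x_0-x|<\frac12R$ and $R_0^2-|p-y_0|^2\ge\tau R_0$.

Let $r=4^j\tau\le R_0$ with $j\ge1$. The ball $B(x_0+\frac34re,\frac14r)$ does not meet $\overline D$
and lies in the annulus $\{y:\frac12r<|y-x_0|<r\}$.
By \eqref{eq-porous}, it contains a ball $B_j$ of radius $\frac14\eps_0r$, whose distance to $E$
is at least $\frac14\eps_0r$. The balls $B_j$ are pairwise disjoint.
For $y\in B_j$, we have $|y-y_0|^2-R_0^2\le3rR_0$ and $|y-p|\le2r$. Together with \eqref{eq-dens-low},
this gives
\[
P_D(p,y)\gtrsim\Bigl(\frac{\tau}{r}\Bigr)^sr^{-n} \quad\text{and}\quad
V(y)\gtrsim r^\ka\Theta(x_0,r) \quad\text{for } y\in B_j.
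\]
The ball $B_j$ thus contributes $\gtrsim\tau^\ka4^{j(\ka-s)}\Theta(x_0,4^j\tau)$ to the integral
in~\eqref{eq-Poisson}.
On the other hand, $V(p)\lesssim\tau^\ka\Theta(x_0,10\tau)$, by \eqref{eq-dens-up} with radius $2\tau$.
\end{proof}

If $d\ge n-s$, then $\ka\ge s$ and all the coefficients in \eqref{eq-touch} are at least one.
The density can then not remain essentially constant over many scales.
This is what causes the drop.

\begin{proof}[Proof of Theorem~\ref{thm-main}\,{\rm(b)}]
By K\"aenm\"aki--Rajala--Suomala~\cite[Theorem~2.1]{KRS}, there are partitions $\D_k$, $k\ge0$,
of $E$ into Borel sets such that $\D_{k+1}$ refines $\D_k$, and each $Q\in\D_k$ satisfies
\[
E\cap B(x_Q,\tfrac16\cdot4^{-k})\subset Q\subset\Bc(x_Q,\tfrac43\cdot4^{-k})
\quad\text{for some } x_Q\in E.
\]
In particular, $\sigma(Q)\simeq4^{-kd}$.
Let $m$ be a large integer. For $Q\in\D_k$ with $\om(Q)>0$, and $P\in\D_{k+m}$ with $P\subset Q$, put
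\[
a_P=\frac{\om(P)}{\om(Q)} \quad\text{and}\quad b_P=\frac{\sigma(P)}{\sigma(Q)}.
\]
We claim that $m$ can be chosen, depending only on $n$, $s$, $d$ and $C_0$, so that every such $Q$
contains some $P$ with $a_P\notin[\frac12b_P,2b_P]$.

Suppose that $Q$ contains no such $P$. Apply Proposition~\ref{prop-touch} with $x=x_Q$ and
$R=\frac16\cdot4^{-k}$, and let $\tau=6\cdot4^{-k-m}$.
For $\tau\le r\le\frac12R$, we have $E\cap B(x_0,r)\subset Q$, and the sets in $\D_{k+m}$ have
diameter less than $\frac12r$.
Those which meet $B(x_0,r)$ thus lie in $Q\cap B(x_0,\frac32r)$, and those which meet
$B(x_0,\frac12r)$ lie in $B(x_0,r)$. Summing over them and using \eqref{eq-AD}, we see that
\[
\Theta(x_0,r)\simeq\frac{\om(Q)}{\sigma(Q)} \quad\text{for } \tau\le r\le\tfrac12R,
\]
with constants independent of $m$.
For large $m$, all the radii in \eqref{eq-touch} belong to this range, and the sum has at least $m-C$ terms.
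Since $\ka\ge s$, we get $m-C\lesssim1$. This is false for large $m$, and the claim follows.

Fix such an $m$. For the set $P$ given by the claim,
$(\sqrt{a_P}-\sqrt{b_P}\,)^2\gtrsim b_P\gtrsim4^{-md}$.
Hence there is $0<\delta<1$, independent of $Q$, such that
\[
\sum_{P\subset Q}\sqrt{a_Pb_P}=1-\frac12\sum_{P\subset Q}\bigl(\sqrt{a_P}-\sqrt{b_P}\,\bigr)^2\le1-\delta.
\]
Iterating this estimate, and using the Cauchy--Schwarz inequality for $\D_0$, gives
\begin{equation} \label{eq-Hell}
\sum_{Q\in\D_{jm}}\sqrt{\om(Q)\sigma(Q)}\lesssim(1-\delta)^j, \quad j\ge0.
\end{equation}

Define $\eps>0$ by $4^{-m\eps}=1-\delta$. Let $\ell_j=4^{-jm}$ and let $F_j$ be the union of
all $Q\in\D_{jm}$ with $\om(Q)\ge\ell_j^{d-\eps}$.
The remaining $Q\in\D_{jm}$ satisfy $\om(Q)\lesssim\ell_j^{-\eps/2}\sqrt{\om(Q)\sigma(Q)}$,
and so by \eqref{eq-Hell},
\[
\om(E\setm F_j)\lesssim\ell_j^{-\eps/2}(1-\delta)^j=(1-\delta)^{j/2}.
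\]
The Borel--Cantelli lemma shows that $F=\bigcup_{i}\bigcap_{j\ge i}F_j$ has full $\om$-measure.
Each $F_j$ consists of at most $\ell_j^{\eps-d}$ sets of diameter at most $3\ell_j$.
Therefore $\dim_HF\le d-\eps$.
\end{proof}

\end{document}
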